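\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thA}{Theorem 6.2}
\newtheorem*{thB}{Theorem 7.1}
\numberwithin{equation}{section}

\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\fa{{\mathfrak a}}
\newcommand\ff{{\mathfrak f}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fl{{\mathfrak l}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fr{{\mathfrak r}}
\newcommand\ft{{\mathfrak t}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cW{{\mathcal W}}
\newcommand\dd{\partial}
\newcommand\dc{\overline{\partial}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ad{\operatorname{ad}}
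\newcommand\om{\omega_{(1)}}
\newcommand\tth{\widetilde{\theta}}

\begin{document}

\title[Modular Graph Tensors]
{Modular Graph Tensors and the Johnson Homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A modular graph tensor of a compact Riemann surface $C$ is the integral
over $C^n$ of a product of Arakelov Green functions, one for each edge of
a graph, against holomorphic and antiholomorphic $1$-forms.
We prove that in each genus $g\geq 2$ every such tensor, with any number
of loops, is a universal rational polynomial in integrals attached to
trees. In particular it is a single-valued period of the unipotent
fundamental group of $C$. We also show that the complex algebra generated
by these integrals is free, with generators indexed by an explicit part
of the image of the Johnson homomorphisms.
The proof compares two complex versions of Kawazumi's harmonic Magnus
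expansion on the configuration spaces of $C$.
\end{abstract}

\maketitle

\begin{center}
Introduction
\end{center}

Let $C$ be a compact Riemann surface of genus $g\geq 2$. By integrating
products of its Arakelov Green function over powers of $C$ one obtains
many tensor fields on the moduli space $\mathbb M_g$, the modular graph
tensors. Our aim is to determine the algebra they generate. Our tool is
the harmonic Magnus expansion of Kawazumi \cite{K1}.

For a $2$-form $\nu$ put
$\langle\nu\rangle:=\frac{\sqrt{-1}}{2\pi}\int_C\nu$.
A {\bf frame} is a basis $\psi_1,\dots,\psi_g$ of the holomorphic
$1$-forms. It determines antiholomorphic forms $\chi_J$ with
$\langle\psi_I\wedge\chi_J\rangle=\delta_{IJ}$. Put
$\mu:=\frac1g\sum_I\psi_I\wedge\chi_I$. Let $G(x,y)$ be the Green function
with singularity $-\log|x-y|^2$ and $\langle G(x,\cdot)\mu\rangle=0$.
The Green operator $(\Phi\nu)(x):=\langle G(x,\cdot)\nu\rangle$ satisfies
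\begin{equation}\label{green}
\dd\dc\Phi\nu=\langle\nu\rangle\mu-\nu,\qquad
\langle(\Phi\nu)\mu\rangle=0 .
\end{equation}
A {\bf tree form} is a form built from the $\psi_I$ and $\chi_I$ by
products and the operations $\nu\mapsto\Phi\nu$, $\dd\Phi\nu$,
$\dc\Phi\nu$. Its degree is the number of $\psi$'s and $\chi$'s used.
If $\nu$ is a tree $2$-form of degree $m$, we call $\langle\nu\rangle$ a
{\bf tree tensor} of degree $m-2$. It is the integral attached to a tree
with $m$ legs. Let $\cR$ be the $\bQ$-algebra of functions of a framed
surface generated by the tree tensors.

Now let $\Gamma$ be any graph with vertices $1,\dots,n$. Multiple edges
are allowed, but no edge joins a vertex to itself. For tree $2$-forms
$\nu_i$ we call
\begin{equation}\label{mgt}
\Bigl(\frac{\sqrt{-1}}{2\pi}\Bigr)^{n}\int_{C^n}\
\prod_{\text{edges }ij}G(x_i,x_j)\ \prod_{i=1}^n\nu_i(x_i)
\end{equation}
a {\bf modular graph tensor}. When each $\nu_i$ has the form
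$\psi_I\wedge\chi_J$, these are the components of the tensors of D'Hoker
and Schlotterer \cite{DS1}. Their contractions include the invariant of
Kawazumi \cite{K2} and Zhang \cite{Z}, the values at integers $k\geq2$ of
the zeta function of the Arakelov Laplacian, and the higher genus modular
graph functions of D'Hoker, Green and Pioline \cite{DGP}, which appear in
the low energy expansion of the genus two superstring amplitude.

There are two lines of earlier work on the structure of these integrals.
In genus one they are the modular graph functions of \cite{DGGV}.
Brown \cite{Br} built an algebra of single-valued periods from the
unipotent fundamental group of a punctured elliptic curve and predicted
that it contains them, and Panzer \cite{P} announced a proof.
In higher genus, explicit identities have been found. A one-loop graph of
genus two was reduced to trees in \cite{DMPS}. An infinite family of
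identities between one-loop graphs and trees, and certain families with
more loops, were proved in \cite{DS1}. Tree and one-loop tensors also
enter the flat connections of \cite{DESZ2}. To our knowledge there has
been no counterpart of Brown's picture for $g\geq2$, no reduction valid
for all graphs, and no description of all algebraic relations.
The link between these tensors and single-valued periods is among the
open directions in \cite[\S1.3]{DESZ1} and \cite{BBM}.
We prove the following.

\begin{thA}
Let $g\geq2$. Every modular graph tensor is a polynomial in tree tensors,
with rational coefficients independent of $C$ and of the frame.
If $\Gamma$ has $w$ edges and each $\nu_i$ has the form
$\psi_I\wedge\chi_J$, the polynomial can be taken homogeneous of degree
$2w$.
\end{thA}

This fails in genus one. There $\psi\wedge\chi=\mu$ and $\Phi\mu=0$, so
$\cR=\bQ$, while two vertices joined by two edges give a nonconstant
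Eisenstein series.

Let $H$ be the first homology group of the surface. The mapping class
group determines a graded Lie algebra $\fm$ of outer derivations of the
Lie algebra of the surface group (\S7). For $g\geq3$ it is the rational
image of the Johnson homomorphisms, and Hain \cite{H2} proved that it is
generated by its degree one part $\bigwedge^3H/H$. A splitting of $H$ into
two Lagrangians makes $\fm$ bigraded. Let $\fm_+$ be the sum of the
components for which both degrees are positive.

\begin{thB}
Let $g\geq2$. The $\bC$-span of $\cR$ is a polynomial algebra, freely
generated by elements of $\cR$ indexed by a homogeneous basis of $\fm_+$.
\end{thB}

Kawazumi's idea in \cite{K1} is to solve the flatness equation degree by
degree with a Green operator. This attaches to a surface a canonical
Magnus expansion of its fundamental group, and the change of this
expansion under the mapping class group is given by the Johnson
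homomorphisms. We use the idea twice, with $\dd\Phi$ and with
$\dc\Phi$ in place of his real operator. The first of the resulting
connections is that of D'Hoker, Hidding and Schlotterer \cite{DHS}, taken
modulo the surface relation. The two expansions differ by an automorphism
which does not depend on the marking. Hodge theory extends this
automorphism to the configuration space of $n$ points; explicit
connections in several variables are given in \cite{DS2}. We show that
polynomials in its coefficients are stable under integration over one of
the points.

Part I contains the algebra needed for this. In \S2 we prove that the
relevant derivations for $n$ points are determined, up to inner ones, by
those for $n-1$ points. This is a variant of the injectivity theorems of
Ihara--Kaneko \cite{IK}, Nakamura--Takao--Ueno \cite{NTU} and Takao
\cite{T}. In \S3 we construct primitives, and read off the obstruction to
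their existence on the stabilizers of a twisted action. That obstruction
turns out to be the integral we want. Integration by finding primitives
inside a fixed algebra is Brown's strategy, which he proposes for genus
one in \cite{Br}.

Part II treats Riemann surfaces. The two expansions are constructed in
\S4, and the integration is carried out in \S5. In \S6 we identify the
resulting constants with tree tensors. That trees compute the real mixed
Hodge structure of the fundamental group is a theorem of Goncharov
\cite{G}; we reprove the form of it that we need. Algebraic independence
is proved in \S7.

\tableofcontents

\part{Derivations of Surface Braid Lie Algebras}

\section{Surface Braid Lie Algebras}

In Part I the ground field is $\bQ$, and $g\geq2$. Lie algebras and modules
are graded, with finite dimensional homogeneous parts and degrees bounded
below. A hat denotes completion with respect to the degree.

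Let $H$ have a symplectic basis $a_I,b_I$, with $a_I\cdot b_J=\delta_{IJ}$.
The Lie algebra $\ft_n$ is generated by copies $h^{(i)}$, $1\leq i\leq n$,
of the elements $h\in H$ and by elements $t_{ij}=t_{ji}$, $i\neq j$.
The relations are, for distinct $i,j,l$,
\begin{equation}\label{rel}
[h^{(i)},k^{(j)}]=(h\cdot k)\,t_{ij},\quad [h^{(l)},t_{ij}]=0,\quad
\sum_I[a_I^{(i)},b_I^{(i)}]+\sum_{j\neq i}t_{ij}=0 .
\end{equation}
We put $\fp:=\ft_1$ and $\ft_0:=0$. Bracketing the last relation with
$h^{(j)}$, and then using
$t_{il}+t_{jl}=[a_1^{(i)}+a_1^{(j)},b_1^{(l)}]$, we get
\begin{equation}\label{diag}
[h^{(i)}+h^{(j)},t_{ij}]=0,\qquad [t_{il}+t_{jl},t_{ij}]=0 .
\end{equation}
Give $a_I$, $b_I$, $t_{ij}$ the bidegrees $(1,0)$, $(0,1)$, $(1,1)$.
The degree is the sum of the two entries. For any bigraded space put
$V_+:=\bigoplus_{p,q>0}V^{p,q}$. We use the following known facts.

\smallskip
(A) The kernel $\fl_i$ of the map $\ft_n\to\ft_{n-1}$ forgetting the index
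$i$ is generated by the $h^{(i)}$ and the $t_{ij}$, subject only to the
last relation in \eqref{rel} \cite{Be,NTU,H2}. So it is free if $n\geq2$.

(B) The Lie algebra $\fp$ has trivial center \cite{AK}. The kernel of the
map from the free Lie algebra on $H$ to $\fp$ has as abelianization a free
$U\fp$-module on the relator \cite{L}.
\smallskip

By (B) we have the free resolution
$0\to U\fp\to U\fp\otimes H\to U\fp\to\bQ$. Its dual is the same complex
for right modules, so
\begin{equation}\label{pd}
H^0(\fp;U\fp)=H^1(\fp;U\fp)=0 .
\end{equation}
By (A) and (B) the center of $\ft_n$ is trivial. We identify its elements
with inner derivations.

For $n\geq1$ let $\fa_n$ be the Lie algebra spanned by the derivations of
$\ft_n$ of positive degree which preserve every $\fl_i$, and whose induced
derivations on the $n$ quotients $\ft_n\to\fp$ agree modulo inner ones.
It is bigraded, and contains $\ft_n$ and the $\fl_i$ as ideals. Put
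$\fa_0:=\fa_1/\fp$. Forgetting an index gives a homomorphism
$\fa_n\to\fa_{n-1}$. We define the prounipotent group
$$
\Lambda_n:=\exp\widehat{\fa}_{n,+},
$$
and denote by $\cO(\Lambda_n)$ the graded algebra of polynomials in the
coordinates of the logarithm.

\section{Forgetting a Point}

\begin{theorem}\label{kernel}
For $n\geq1$ the kernel of the map $\fa_n\to\fa_{n-1}$ forgetting the
index $n$ is $\fl_n$.
\end{theorem}

We first prove a lemma. Let $\fk$ be either $\fp$ or a free Lie algebra on
homogeneous generators $x_1,\dots,x_r$, $r\geq2$. Let $\fk\times\fk$ act
on $U:=U\fk$ by $(x,y)u=xu-uy$.

\begin{lemma}\label{van}
Let $k\geq1$.
\begin{enumerate}
\item The $\fk\times\fk$-module $U^{\otimes k}$ has no nonzero invariants,
and every homogeneous $1$-cocycle with values in it is a coboundary.
\item An element of $U^{\otimes k}$ killed by the diagonal of
$\fk\times\fk$ is a multiple of $1^{\otimes k}$.
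\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k=1$. For $\fk=\fp$, apply the Hochschild--Serre sequence and
\eqref{pd} to the first factor. For free $\fk$ there are clearly no
invariants. Given a cocycle $c$, put $m_i:=c(x_i,0)$ and $u_j:=c(0,x_j)$.
Then $x_iu_j=-m_ix_j$ for all $i,j$. Taking $j\neq i$ we find
$m_i=x_iv_i$ for some $v_i\in U$. Hence $u_j=-v_ix_j$ for all $i,j$. So
$v_i$ is independent of $i$, and $c$ is its coboundary.

For general $k$, filter $U\otimes U^{\otimes(k-1)}$ by the degree of the
second factor. The successive quotients are sums of shifted copies of $U$,
and the filtration is finite in each degree. Since $\fk$ is finitely
generated, the assertion follows from the case $k=1$.

(2) The diagonal acts by the adjoint action. By the
Poincar\'e--Birkhoff--Witt theorem, $U^{\otimes k}$ is the direct sum of
$\bQ1^{\otimes k}$ and of submodules of the $\fk^{\otimes m}$, $m\geq1$.
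Take an invariant in $\fk\otimes\fk^{\otimes(m-1)}$ and consider its
component of lowest degree in the second factor. The first entries of this
component are central in $\fk$, so they vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
Clearly $\fl_n$ lies in the kernel. For $n=1$ the theorem is the
definition of $\fa_0$. Let $n\geq2$, and let $D$ be a homogeneous element
of the kernel. The derivation it induces on $\ft_n/\fl_1\cong\ft_{n-1}$
maps to zero in $\fa_{n-2}$; for $n=2$ this is the agreement condition in
the definition of $\fa_2$. By induction we may subtract an element of
$\fl_n$ from $D$ and assume
$$
D(\ft_n)\subset\fr:=\fl_1\cap\fl_n .
$$

By (A), $\fr$ is the ideal of $\fl_n$ generated by $t_{1n}$, and
$\fk:=\fl_n/\fr$ is of the kind considered in the lemma. Exchanging the
indices $1$ and $n$ identifies $\fl_1/\fr$ with $\fk$. Thus
$\fk\times\fk=(\fl_n+\fl_1)/\fr$ is an ideal of $\ft_n/\fr$.
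The abelianization of $\fr$ is the free $U\fk$-module on $t_{1n}$. This
follows from (B) if $n=2$, and from Lazard elimination if $n\geq3$. By
\eqref{diag} it is therefore isomorphic to $U$ as a $\fk\times\fk$-module,
with $t_{1n}$ corresponding to $1$. Being a subalgebra of $\fl_n$, the Lie
algebra $\fr$ is free. So the quotient $M_k:=\fr_k/\fr_{k+1}$ of its lower
central series is the direct summand of Lie elements in $U^{\otimes k}$.

Suppose $D(\ft_n)\subset\fr_k$, and let $\overline D:\ft_n\to M_k$ be the
induced cocycle. Its restriction to $\fr$ is a map of $\ft_n$-modules.
By Lemma \ref{van}(2), $\overline D(t_{1n})$ is a multiple of
$1^{\otimes k}$. It must vanish: for $k\geq2$ the element $1^{\otimes k}$
is not a Lie element, and for $k=1$ we use that $D$ has positive degree.
Hence $\overline D$ factors through $\ft_n/\fr$. By Lemma \ref{van}(1),
after subtracting an element of $\fr_k$ from $D$, we may assume that
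$\overline D$ vanishes on the ideal $\fk\times\fk$. Its values are then
invariant under this ideal, so $\overline D=0$. That is,
$D(\ft_n)\subset\fr_{k+1}$.

Since $\fr_k$ lies in degrees $\geq2k$, after finitely many steps $D$
vanishes on the generators.
\end{proof}

\section{A Twisted Action and its Primitives}

Fix $n\geq1$. We write $\fl:=\fl_n$ and $\Lambda:=\Lambda_n$, and omit the
superscript $(n)$. Put
$$
\ff:=\bigoplus_{p>0,\ q\geq0}\fl^{p,q},\qquad
\ff_1:=\bigoplus_{q\geq0}\fl^{1,q},\qquad
\ff_a:=\bigoplus_{p>0}\fl^{p,0}.
$$
The subalgebra $\ff_a$ is generated by the $a_I$. The projection
$\pi:\ff\to\ff_a$ is a homomorphism with kernel $\fl_+$. Let $\alpha_I$ be
the linear form on $\ff$ giving the coefficient of $a_I$.

\begin{lemma}\label{free}
The Lie algebra $\ff$ is freely generated by $\ff_1$.
\end{lemma}

\begin{proof}
Let $L$ be the free Lie algebra on the $a_I$, $b_I$ and $t_{nj}$. By Lazard
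elimination the ideal $\bigoplus_{p>0}L^{p,*}$ is free on $L^{1,*}$. The
relator of $\fl$ lies in $L^{1,*}$, and so do its iterated brackets with
the $b_I$. By (A), $\ff$ is the quotient of this free Lie algebra by the
ideal these elements generate. They span a subspace of the space of
generators, so the quotient is free.
\end{proof}

Let $N$, $N_a$, $N_+$ be the subgroups of $\exp\widehat\fa_n$ with Lie
algebras $\widehat\ff$, $\widehat\ff_a$, $\widehat\fl_+$. We regard
$\alpha_I$ also as an additive character of $N$. Since
$[\fa_{n,+},\ff]\subset\fl_+$, conjugation by $s\in\Lambda$ preserves $N$
and does not change $\pi$. Therefore
\begin{equation}\label{act}
u*s:=\pi(u)\,s\,u^{-1}
\end{equation}
is an action of $N$ on $\Lambda$. The orbit of $s$ is $sN_+$, the group
$N_+$ acts simply transitively on it, and the stabilizer of $s$ is
$s^{-1}N_as$. For $\xi\in\ff$ and $Q\in\cO(\Lambda)$ put
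$(X_\xi Q)(s):=\frac{d}{dt}\big|_{t=0}Q(e^{t\xi}*s)$.

\begin{proposition}\label{prim}
Let $P\in\cO(\Lambda_n)$ be homogeneous of degree $k$, and let $\alpha$ be
a linear form on $\ff_1$ supported in degree $r$. There exist
$Q\in\cO(\Lambda_n)$ of degree $k+r$ and $c_I\in\cO(\Lambda_{n-1})$ of
degree $k+r-1$ such that
$$
\alpha(\xi)P=X_\xi Q+{\sum}_I\alpha_I(\xi)\,c_I
\qquad\text{for all }\xi\in\ff_1 .
$$
\end{proposition}

\begin{proof}
Adjoin a variable $\tau$ of degree $k+r$. By Lemma \ref{free} the vector
fields $X_\xi+\alpha(\xi)P\,\dd/\dd\tau$, $\xi\in\ff_1$, define an
infinitesimal action of $\ff$ on $\Lambda\times\mathbb A^1$. An element of
degree $m$ lowers the degree of polynomials by $m$. Hence this integrates
to an action $(s,\tau)\mapsto(u*s,\tau+Z(u,s))$ of $N$, where $Z$ is a
polynomial satisfying
\begin{equation}\label{coc}
Z(uv,s)=Z(u,v*s)+Z(v,s).
\end{equation}
On the stabilizer of $s$ the function $Z(\cdot,s)$ is a character. As
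$\ff_a$ is generated by the $a_I$, this character is
$\sum_Ic_I(s)\alpha_I$, where
\begin{equation}\label{formula}
c_I(s):=Z(s^{-1}e^{a_I}s,\ s).
\end{equation}
If $v$ fixes $s$, then \eqref{coc} gives $Z(uvu^{-1},u*s)=Z(v,s)$. Also
$\alpha_I(uvu^{-1})=\alpha_I(v)$. So the polynomials $c_I$ are
$N$-invariant, and descend to $\Lambda/N_+$. By Theorem \ref{kernel},
$\fa_{n,+}/\fl_+$ is a graded subspace of $\fa_{n-1,+}$. Hence the $c_I$
are pullbacks of elements of $\cO(\Lambda_{n-1})$.

The function $Z'(u,s):=Z(u,s)-\sum_Ic_I(s)\alpha_I(u)$ again satisfies
\eqref{coc}, and it vanishes when $u$ fixes $s$. Choose a graded complement
$\mathfrak c$ of $\fl_+$ in $\fa_{n,+}$. The map
$N_+\times\exp\widehat{\mathfrak c}\to\Lambda$,
$(u,\sigma)\mapsto u*\sigma$, is triangular with respect to the degree, so
it has a polynomial inverse. Define $Q(u*\sigma):=Z'(u,\sigma)$. Since $N$
is the product of $N_+$ and the stabilizer of $\sigma$, the same formula
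holds for all $u\in N$. By \eqref{coc} we get
$$
Q(u*s)-Q(s)=Z'(u,s)
$$
for all $u$ and $s$. Differentiating at $u=1$ gives the required identity.
All the constructions are homogeneous, which gives the degrees.
\end{proof}

\part{Harmonic Magnus Expansions and Graph Integrals}

\section{Two Magnus Expansions}

We say that a vector of Hodge type $(-p,-q)$ has bidegree $(p,q)$.
Let $V$ be a finite dimensional complex vector space with filtrations
$W,F,\overline F$, such that $F$ and $\overline F$ induce a Hodge
decomposition on each $\gr^W_mV$. We do not require $\overline F$ to be
conjugate to $F$. The following is due to Deligne \cite{D}.

\begin{lemma}\label{del}
There is a unique pair of isomorphisms $\theta,\tth:V\to\gr^WV$ preserving
$W$ and inducing the identity on $\gr^WV$, such that $\theta$ preserves
$F$, $\tth$ preserves $\overline F$, and
$\tth\theta^{-1}-1\in\operatorname{End}(\gr^WV)_+$.
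The pair is functorial and compatible with tensor products and duals.
\end{lemma}

We recall the construction. Choose $\phi$ and $\widetilde\phi$ satisfying
all the conditions but the last. A bidegree with $p+q>0$ satisfies exactly
one of the conditions $q\leq0$, $\ p,q>0$, $\ p\leq0$. So there is a unique
factorization $\widetilde\phi\phi^{-1}=\widetilde u^{-1}su$ into elements
of the three corresponding unipotent groups. Then $\theta=u\phi$ and
$\tth=\widetilde u\widetilde\phi$. In particular $s=\tth\theta^{-1}$ is a
polynomial in $\widetilde\phi\phi^{-1}$.

Let $C$ be a framed surface, and let $Y_n\subset C^n$ be the configuration
space of $n\geq1$ distinct ordered points. Paths are composed from right
to left. We use two results.

\smallskip
(C) For $y,y'\in Y_n$, the unipotent completion of the vector space spanned
by the homotopy classes of paths from $y$ to $y'$ carries a natural mixed
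Hodge structure. Composition, the coproduct and the maps induced by
morphisms of varieties respect it. These structures form an admissible
unipotent variation over $Y_n\times Y_n$ \cite{H1,HZ}.

(D) The associated graded space for $W$ is $U\ft_n\otimes\bC$, compatibly
with the forgetful maps \cite{Be,NTU,H2}. Here we take for $a_I,b_I$ the
basis of $H_1(C;\bC)$ dual to $\psi_I,\chi_I$. The bidegree of \S1 then
agrees with the one just defined.
\smallskip

From now on we extend scalars to $\bC$ where needed, and apply statements
about finite dimensional spaces to the quotients by $W_{-k}$.
Lemma \ref{del} assigns to each path $\gamma$ two elements
$\theta(\gamma),\tth(\gamma)\in\exp\widehat\ft_n$. They are multiplicative
in $\gamma$ and depend smoothly on the end points. These are our two Magnus
expansions. Differentiating with respect to the final point we obtain
$\widehat\ft_n$-valued $1$-forms on $Y_n$,
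$$
\cJ:=d\theta\,\theta^{-1},\quad \cK:=d\tth\,\tth^{-1},\qquad
d\cJ=\tfrac12[\cJ,\cJ],\quad d\cK=\tfrac12[\cK,\cK].
$$
On loops at $y$ the expansions give two isomorphisms $\theta_y,\tth_y$ from
the Malcev Lie algebra of $\pi_1(Y_n,y)$ to $\widehat\ft_n$. Define
$$
S_n(y):=\tth_y\,\theta_y^{-1}.
$$
For a path $\gamma$ from $y$ to $y'$ we have
$S_n(y')=\tth(\gamma)S_n(y)\theta(\gamma)^{-1}$. Hence
\begin{equation}\label{ds}
dS_n=\cK S_n-S_n\cJ .
\end{equation}
Moreover the class $S_0$ of $S_1(x)$ modulo inner automorphisms does not
depend on $x\in C$. By functoriality $\cJ$, $\cK$ and $S_n$ are compatible
with forgetting points. It follows that $S_n\in\Lambda_n(\bC)$ for all
$n\geq0$.

We denote the $(1,0)$- and $(0,1)$-parts of a $1$-form by one and two
primes, and the part of degree $m$ by a subscript $(m)$. Put
$$
\om:={\sum}_{i,I}\bigl(\psi_I(x_i)\,a_I^{(i)}+\chi_I(x_i)\,b_I^{(i)}\bigr).
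$$
The next lemma shows that $\theta$ and $\tth$ are harmonic Magnus
expansions. For the general form of a connection in Deligne's splitting
see \cite{Pe}.

\begin{lemma}\label{type}
\begin{enumerate}
\item We have $\cJ''=\om''$ and $\cK'=\om'$. The form $\cJ'-\om'$ has only
components of bidegree $(1,q)$ with $q\geq1$, and $\cK''-\om''$ has only
components of bidegree $(p,1)$ with $p\geq1$.
\item If $n=1$, then
$$
\cJ=\om+\tfrac12\,\dd\Phi[\cJ,\cJ],\qquad
\cK=\om-\tfrac12\,\dc\Phi[\cK,\cK].
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the trivialization $\theta$ the variation has the constant Hodge
filtration and the connection $d-\cJ$. Apply this connection to the section
$1\in F^0$. Since $F$ is holomorphic, $\cJ''$ has only bidegrees with
$p=0$. By Griffiths transversality $\cJ'$ has only bidegrees with $p\leq1$.
In the same way $\cK'$ has $q=0$ and $\cK''$ has $q\leq1$.

By \eqref{ds} we have $\cK=dS_n\,S_n^{-1}+S_n(\cJ)$, so that
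$\cJ\equiv\cK$ modulo $\widehat\ft_{n,+}$. Comparing components, $\cJ''$
has bidegree $(0,1)$, $\cK'$ has bidegree $(1,0)$, and the differences
$\cJ'-\cK'$ and $\cK''-\cJ''$ have the bidegrees stated in the lemma.
It remains to identify $\cJ_{(1)}=\cK_{(1)}$. By functoriality we may take
$n=1$. This form is closed, and each coefficient has pure type, so it is
harmonic. Its integral along a loop is the homology class of the loop.
Hence it equals $\om$.

(2) Let $\rho$ be the part of $\log S_1$ with $p=1$. The part of \eqref{ds}
with $p=1$ gives $\dd\rho=\om'-\cJ'$. Thus $\cJ=\om-\dd\rho$ and
$\dd\dc\rho=d\cJ=\frac12[\cJ,\cJ]$. By \eqref{green},
$\rho+\frac12\Phi[\cJ,\cJ]$ is constant. The proof for $\cK$ is the same.
\end{proof}

\begin{lemma}\label{growth}
Fix $x_1,\dots,x_{n-1}$, and let $z$ be a coordinate centered at one of
these points. As $x_n$ approaches that point, each matrix entry of $S_n$ is
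$O(|\log|z||^k)$ for some $k$.
\end{lemma}

\begin{proof}
Let $E$ be the logarithm of the local monodromy. By admissibility,
$\exp(-\frac{\log z}{2\pi\sqrt{-1}}E)F_z$ extends holomorphically over
$z=0$, inducing the constant filtration on $\gr^W$. So in the construction
following Lemma \ref{del} we may take $\phi$ to be a polynomial in $\log z$
with holomorphic coefficients, and $\widetilde\phi$ to be its complex
conjugate. Both are unipotent in a fixed splitting of $W$, and $S_n$ is a
polynomial in their entries.
\end{proof}

\section{Integration along the Fiber}

For $n\geq0$ let
$$
\cF_n:=\{P(S_n)\ ;\ P\in\cO(\Lambda_n)\}.
$$
This is a $\bQ$-algebra of functions of a framed surface with $n$ distinct
points. We say that $P(S_n)$ has degree $k$ if $P$ is homogeneous of
degree $k$. Forgetful maps pull $\cF_m$ back into $\cF_n$.
The elements of $\cF_0$ are the single-valued periods of the unipotent
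fundamental group of $C$ meant in the Introduction.

By a {\bf kernel} of degree $r$ we mean a form $\lambda(\cJ')$ or
$\lambda(\cK'')$ on $Y_1=C$, where $\lambda$ is a rational linear form on
the degree $r$ part of $\fp$. Kernels are smooth on all of $C$, and they
include the $\psi_I$ and $\chi_I$.

\begin{proposition}\label{int}
Let $n\geq1$ and $f\in\cF_n$. Let $\kappa$ and $\beta$ be kernels of types
$(1,0)$ and $(0,1)$. Then the integral $\langle f\,\kappa\wedge\beta\rangle$
over the variable $x_n$ belongs to $\cF_{n-1}$. If $f$, $\kappa$, $\beta$
have degrees $k$, $r$, $m$, it has degree $k+r+m-2$.
\end{proposition}

\begin{proof}
Let only $x_n$ vary. Then $\cJ$ and $\cK$ take values in $\widehat\fl_n$,
because their images in $\widehat\ft_{n-1}$ are pulled back from $Y_{n-1}$.
By Lemma \ref{type}(1), $\cJ'$ takes values in $\widehat\ff_1$, and
$\cK'=\pi(\cJ')$. Thus \eqref{ds} reads
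$\dd S_n=\pi(\cJ')S_n-S_n\cJ'$, which is the infinitesimal form of the
action \eqref{act}. So for $Q\in\cO(\Lambda_n)$ we have
$$
\dd\bigl(Q(S_n)\bigr)=(X_{\cJ'}Q)(S_n).
$$
We have $\alpha_I(\cJ')=\psi_I$. By functoriality $\kappa=\alpha(\cJ')$ for
a linear form $\alpha$ on $\ff_1$. Write $f=P(S_n)$, with $P$ homogeneous,
and substitute $\xi=\cJ'$ in Proposition \ref{prim}. We obtain
$$
f\kappa=\dd h+{\sum}_Ic_I(S_{n-1})\,\psi_I,\qquad h:=Q(S_n)\in\cF_n .
$$
Multiply by $\beta$ and integrate. The form $\beta$ is smooth and $h$ has
logarithmic growth by Lemma \ref{growth}, so Stokes' theorem produces no
boundary terms at $x_1,\dots,x_{n-1}$. Hence
$$
\langle f\,\kappa\wedge\beta\rangle
={\sum}_Ic_I(S_{n-1})\langle\psi_I\wedge\beta\rangle
-\langle h\,\dd\beta\rangle .
$$
If $m=1$, then $\langle\psi_I\wedge\beta\rangle$ is a rational constant and
$\dd\beta=0$, and we are done. If $m\geq2$, then $\beta$ is $\dc$-exact by
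Lemma \ref{type}(2), so $\langle\psi_I\wedge\beta\rangle=0$. The flatness
of $\cK$ on $C$ reads $\dd\cK''=[\om',\cK'']$. So
$\dd\beta=\sum_I\psi_I\wedge\beta_I$ with kernels $\beta_I$ of degree
$m-1$. The proposition follows by induction on $m$.
\end{proof}

\begin{proposition}\label{G}
The Green function $G(x_1,x_2)$ is an element of $\cF_2$ of degree $2$.
\end{proposition}

\begin{proof}
Let $\delta$ be the component of $\log S_2$ of bidegree $(1,1)$, and let
only $x_2$ vary. By \eqref{ds} and Lemma \ref{type}(1) we have
$\dc\delta=\cK_{(2)}$. Flatness gives
$$
\dd\dc\delta={\sum}_{I,J}\,\psi_I\wedge\chi_J\,[a_I^{(2)},b_J^{(2)}].
$$
The Lie algebra $\fl_2$ is free on the $a_I^{(2)}$ and $b_I^{(2)}$. So there
is a rational linear form $\lambda$ on $\fa_2^{1,1}$ with
$\lambda([a_I^{(2)},b_J^{(2)}])=\delta_{IJ}/g$. The function
$h:=\lambda(\delta)\in\cF_2$ satisfies $\dd\dc h=\mu$ on
$C\setminus\{x_1\}$, and so does $G$. Their difference is harmonic with
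logarithmic growth. Near $x_1$ it is therefore $c\log|z|$ plus a smooth
function, and $c=0$ by Stokes' theorem. So $h-G$ does not depend on $x_2$.
Hence $G=h-\langle h\mu\rangle$, where we integrate over $x_2$. The last
term lies in $\cF_1$ and has degree $2$ by Proposition \ref{int}.
\end{proof}

\section{Reduction to Trees}

Let $\cW$ be the $\cR$-span of the tree forms, including the constant $1$.
It is an algebra stable under $\Phi$ and $\langle\,\cdot\,\rangle$. By
\eqref{green} it is also stable under $\dd$ and $\dc$. The operations
$\Phi$, $\dd$, $\dc$ preserve degrees, and $\langle\,\cdot\,\rangle$ lowers
them by $2$.

\begin{theorem}\label{tree}
We have $\cF_0=\cR$, compatibly with degrees. Every tree $2$-form is a sum
of forms $f\,\kappa\wedge\beta$, where $f\in\cF_1$ and $\kappa,\beta$ are
kernels of types $(1,0)$ and $(0,1)$.
\end{theorem}

\begin{proof}
Let $\mathcal E$ be the algebra of forms on $C$ generated by $\cF_1$ and
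the kernels. By \eqref{ds} it contains $\dd f$ and $\dc f$ for all
$f\in\cF_1$. Let $\nu$ be a $2$-form in $\mathcal E$. Proposition \ref{int}
for $n=1$ gives $\langle\nu\rangle\in\cF_0$. Propositions \ref{G} and
\ref{int} for $n=2$ give $\Phi\nu\in\cF_1$. So $\mathcal E$ contains all
tree forms. This proves the last assertion and the inclusion
$\cR\subset\cF_0$.

For the other inclusion take $n=1$. Lemma \ref{type}(2) computes $\cJ_{(m)}$
and $\cK_{(m)}$ recursively, and shows that their coefficients are elements
of $\cW$ of degree $m$. The values of $S_1$ lie in a single coset of
$\exp\widehat\fp_+$. So we can write
$$
S_1(x)=e^{u(x)}\sigma,\qquad
u:C\to\widehat\fp_+,\qquad\sigma\in\Lambda_1(\bC).
$$
By changing $\sigma$ degree by degree we arrange $\langle u\mu\rangle=0$.
Equation \eqref{ds} becomes
$$
\frac{e^{\ad u}-1}{\ad u}\,du=\cK-e^{\ad u}\sigma(\cJ).
$$
Its part of degree $m\geq2$ has the form
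$$
du_{(m)}+{\sum}_I\bigl(\psi_I\,\sigma(a_I)_{(m)}
+\chi_I\,\sigma(b_I)_{(m)}\bigr)=R_m .
$$
Here $R_m$ is a $1$-form, built with rational coefficients from $\cJ$, $\cK$
and from $u_{(j)}$, $du_{(j)}$, $\sigma(a_I)_{(j)}$, $\sigma(b_I)_{(j)}$
with $j<m$. The first term on the left is exact and the second is harmonic.
Therefore
$$
\sigma(a_I)_{(m)}=\langle R_m\wedge\chi_I\rangle,\qquad
\sigma(b_I)_{(m)}=\langle\psi_I\wedge R_m\rangle,\qquad
u_{(m)}=\Phi\,\dc R_m' .
$$
By induction the coefficients of $u_{(m)}$ are elements of $\cW$ of degree
$m$, and those of $\sigma(a_I)_{(m)}$ and $\sigma(b_I)_{(m)}$ are elements
of $\cR$ of degree $m-1$. Since $S_0$ is the image of $\sigma$ in
$\Lambda_0$, we get $\cF_0\subset\cR$.
\end{proof}

\begin{theorem}\label{main}
Let $g\geq2$. Every modular graph tensor is a polynomial in tree tensors,
with rational coefficients independent of $C$ and of the frame.
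If $\Gamma$ has $w$ edges and each $\nu_i$ has the form
$\psi_I\wedge\chi_J$, the polynomial can be taken homogeneous of degree
$2w$.
\end{theorem}

\begin{proof}
The integrand of \eqref{mgt} has only logarithmic singularities, so we may
integrate over one variable at a time. By Proposition \ref{G} and Theorem
\ref{tree} it is a sum of terms
$f\prod_i(\kappa_i\wedge\beta_i)(x_i)$ with $f\in\cF_n$ and kernels
$\kappa_i,\beta_i$. Apply Proposition \ref{int} to $x_n,\dots,x_1$ in turn.
The result lies in $\cF_0=\cR$. In the special case $f$ has degree $2w$,
and no integration changes the degree.
\end{proof}

\section{Algebraic Independence on the Moduli Space}

Finally we let the surface vary. Let $\mathbb T$ be the Teichm\"uller space
of pointed surfaces of genus $g$, and $\mathcal M_{g,*}$ its mapping class
group. The marking identifies the complex Malcev Lie algebra of
$\pi_1(C,x)$ with a fixed one. Let $\cG$ be the Zariski closure of the
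image of $\mathcal M_{g,*}$ in its automorphism group. This is an extension
of $Sp(H)$ by a prounipotent group. So it is connected and has no
nontrivial characters.

Let $\fm_*\subset\fa_1$ be the graded Lie algebra associated, with respect
to $W$, with the Lie algebra of the prounipotent radical of $\cG$. It is
defined over $\bQ$ and stable under $Sp(H)$. So it is bigraded and does not
depend on the choice of a symplectic basis. It contains $\fp$, and we put
$\fm:=\fm_*/\fp\subset\fa_0$. This is the Lie algebra described in the
Introduction.

\begin{theorem}\label{indep}
Let $g\geq2$. The $\bC$-span of $\cR$ is a polynomial algebra, freely
generated by elements of $\cR$ indexed by a homogeneous basis of $\fm_+$.
More precisely, let $\lambda_j$ be homogeneous rational linear forms on
$\fa_{0,+}$ which restrict to a basis of the graded dual of $\fm_+$. Then
the functions $\lambda_j(\log S_0)$ are free generators.
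\end{theorem}

We use two further results.

\smallskip
(E) The nilpotent quotients of the Malcev Lie algebras of $\pi_1(C,x)$ form
admissible variations of mixed Hodge structure over the moduli space of
pointed surfaces with a level structure \cite{H1,H2}.

(F) The monodromy invariants of an admissible variation over a smooth
variety form a constant subvariation \cite{SZ}.
\smallskip

On $\mathbb T$ we have the frame normalized by the periods along the
$A$-cycles of the marking. Fix $t_0\in\mathbb T$ with this frame. Let
$\theta_0$, $\tth_0$ and $S^\circ=\tth_0\theta_0^{-1}$ be the corresponding
objects of \S4.

\begin{proposition}\label{coset}
The values of $S_1$, on all framed pointed surfaces, form a Zariski dense
subset of the coset $S^\circ\exp\widehat\fm_{*,+}$.
\end{proposition}

\begin{proof}
We work in an arbitrary finite dimensional quotient $V$ of the Malcev Lie
algebra by a step of $W$, and replace all groups by their images.

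We first show that the values lie in the coset. By Chevalley's theorem,
$\cG$ is the stabilizer in $GL(V)$ of a line in a direct sum $T$ of tensor
products of $V$ and $V^*$. As $\cG$ has no characters, it is the pointwise
stabilizer of $T^{\cG}$. Passing to a level structure does not change the
connected group $\cG$. So by (E) and (F), $T^{\cG}$ is a mixed Hodge
substructure of $T$ which is independent of $t\in\mathbb T$.

Any two frames identify $\gr^WV$ with the standard graded space in ways
which differ by an element of $Sp(H)$, and $Sp(H)$ acts trivially on
$\gr^WT^{\cG}$. By the functoriality in Lemma \ref{del}, the restrictions
of $\theta$ and $\tth$ to $T^{\cG}$ are therefore independent of $t$ and of
the frame. Hence $\theta\in\theta_0\cG$ and $\tth\in\tth_0\cG$, so that
$$
(S^\circ)^{-1}S_1\in\Lambda_1\cap\theta_0\cG\theta_0^{-1}.
$$
The group $\theta_0\cG\theta_0^{-1}$ is the pointwise stabilizer of the
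bigraded subspace $\theta_0(T^{\cG})$. So its Lie algebra is bigraded, and
the part of positive degree is $\fm_*$. Thus the intersection above is
$\exp\fm_{*,+}$.

Next we prove density. Let $P$ be a polynomial vanishing on all values of
$S_1$. For any $t,t'\in\mathbb T$, the holomorphic forms of $t$ and the
antiholomorphic forms of $t'$ are complementary in $H^1(C;\bC)$, because
the Hermitian intersection form is definite on both, with opposite signs.
So Lemma \ref{del} applies to $(W,F_t,\overline F_{t'})$. Using the
normalized basis $\psi_I$ of $t$ and the dual basis of antiholomorphic
forms of $t'$, we obtain a matrix $S(F_t,\overline F_{t'})$. It is
holomorphic in $t$ and antiholomorphic in $t'$, and it equals $S_1$ for
$t=t'$. Hence $P(S(F_t,\overline F_{t'}))$ vanishes identically on
$\mathbb T\times\mathbb T$.

Write $F_0:=F_{t_0}$. The function
$\gamma\mapsto P(S(\gamma F_0,\overline F_0))$ is regular on the Zariski
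open subset of $\cG$ where, on $H$, the filtration $\gamma F_0$ is opposed
to $\overline F_0$ and admits a normalized basis. This subset contains the
unipotent radical and the image of $\mathcal M_{g,*}$. On that image the
function vanishes, as we see by taking $t$ in the orbit of $t_0$ and
$t'=t_0$. So it vanishes on the unipotent radical.

Take $m\in\exp\fm_{*,+}$ and $\gamma:=\theta_0^{-1}m\theta_0$. The pair
$(\theta_0\gamma^{-1},\tth_0)$ satisfies the conditions of Lemma \ref{del}
for $(W,\gamma F_0,\overline F_0)$. By uniqueness
$S(\gamma F_0,\overline F_0)=S^\circ m$. Hence $P(S^\circ m)=0$, as
required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Let $\overline S$ be the image of $S^\circ$ in $\Lambda_0(\bC)$. By Theorem
\ref{tree} and Proposition \ref{coset}, the $\bC$-span of $\cR=\cF_0$ is the
coordinate ring of the coset $\overline S\exp\widehat\fm_+$. By the
Campbell--Hausdorff formula, for $v\in\widehat\fm_+$ the function
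$\lambda_j(\log(\overline Se^v))$ is $\lambda_j(v)$ plus a polynomial in the
components of $v$ of smaller degree. So these functions form a system of
polynomial coordinates on the coset.
\end{proof}

Together, Theorems \ref{main} and \ref{indep} give every modular graph
tensor a unique expression as a complex polynomial in the
$\lambda_j(\log S_0)$. An algebraic identity among modular graph tensors
holds on the whole moduli space if and only if it holds for these
polynomials.

As an illustration let $g\geq3$. The degree one part of $\fm_+$ is zero.
The degree two part of $\fm$ is the irreducible representation of $Sp(H)$
with partition $[2,2]$ \cite{H2}, and its component of bidegree $(1,1)$ has
dimension $g^2(g^2-1)/2$. This agrees with the number of components of the
tensor $\langle\Phi(\psi_I\wedge\chi_J)\,\psi_K\wedge\chi_L\rangle$ of the
graph with one edge, which is symmetric in the two pairs of indices and
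traceless in each.

The coefficients in Theorem \ref{main} are rational. Passing to the free
generators of Theorem \ref{indep} introduces constants, which come from the
position of the coset in Proposition \ref{coset}. We have not determined
them, nor have we treated graphs in which an edge lying on a cycle is
differentiated.

\begin{thebibliography}{DESZ2}

\bibitem[AK]{AK} M. Asada and M. Kaneko, On the automorphism group of some
pro-$l$ fundamental groups, Adv. Stud. Pure Math. 12 (1987).

\bibitem[BBM]{BBM} K. Baune, J. Broedel and Y. Moeckli, Single-valued
polylogarithms for higher genera, arXiv:2606.17911.

\bibitem[Be]{Be} R. Bezrukavnikov, Koszul DG-algebras arising from
configuration spaces, Geom. Funct. Anal. 4 (1994).

\bibitem[Br]{Br} F. Brown, A class of nonholomorphic modular forms II:
equivariant iterated Eisenstein integrals, Forum Math. Sigma 8 (2020), e31.

\bibitem[D]{D} P. Deligne, Structures de Hodge mixtes r\'eelles, in Motives,
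Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem[DESZ1]{DESZ1} E. D'Hoker, B. Enriquez, O. Schlotterer and
F. Zerbini, Relating flat connections and polylogarithms on higher genus
Riemann surfaces, arXiv:2501.07640.

\bibitem[DESZ2]{DESZ2} E. D'Hoker, B. Enriquez, O. Schlotterer and
F. Zerbini, Flat connections on moduli spaces I: Local $(1,0)$-extension of
the DHS connection, arXiv:2608.29169.

\bibitem[DGGV]{DGGV} E. D'Hoker, M. B. Green, \"O. G\"urdo\u{g}an and
P. Vanhove, Modular graph functions, arXiv:1512.06779.

\bibitem[DGP]{DGP} E. D'Hoker, M. B. Green and B. Pioline, Higher genus
modular graph functions, string invariants, and their exact asymptotics,
arXiv:1712.06135.

\bibitem[DHS]{DHS} E. D'Hoker, M. Hidding and O. Schlotterer, Constructing
polylogarithms on higher-genus Riemann surfaces, arXiv:2306.08644.

\bibitem[DMPS]{DMPS} E. D'Hoker, C. R. Mafra, B. Pioline and O. Schlotterer,
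Two-loop superstring five-point amplitudes II, arXiv:2008.08687.

\bibitem[DS1]{DS1} E. D'Hoker and O. Schlotterer, Identities among higher
genus modular graph tensors, arXiv:2010.00924.

\bibitem[DS2]{DS2} E. D'Hoker and O. Schlotterer, Single-valued flat
connections in several variables on arbitrary Riemann surfaces,
arXiv:2602.01461.

\bibitem[G]{G} A. B. Goncharov, Hodge correlators, arXiv:0803.0297.

\bibitem[H1]{H1} R. Hain, The de Rham homotopy theory of complex algebraic
varieties I, II, $K$-Theory 1 (1987).

\bibitem[H2]{H2} R. Hain, Infinitesimal presentations of the Torelli groups,
J. Amer. Math. Soc. 10 (1997).

\bibitem[HZ]{HZ} R. Hain and S. Zucker, Unipotent variations of mixed Hodge
structure, Invent. Math. 88 (1987).

\bibitem[IK]{IK} Y. Ihara and M. Kaneko, Pro-$l$ pure braid groups of Riemann
surfaces and Galois representations, Osaka J. Math. 29 (1992).

\bibitem[K1]{K1} N. Kawazumi, Harmonic Magnus expansion on the universal
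family of Riemann surfaces, arXiv preprint, 2006.

\bibitem[K2]{K2} N. Kawazumi, Johnson's homomorphisms and the Arakelov--Green
function, arXiv:0801.4218.

\bibitem[L]{L} J. Labute, Alg\`ebres de Lie et pro-$p$-groupes d\'efinis par
une seule relation, Invent. Math. 4 (1967).

\bibitem[NTU]{NTU} H. Nakamura, N. Takao and R. Ueno, Some stability
properties of Teichm\"uller modular function fields with pro-$l$ weight
structures, Math. Ann. 302 (1995).

\bibitem[P]{P} E. Panzer, Modular graph functions as iterated Eisenstein
integrals, seminar slides, Durham, 2019.

\bibitem[Pe]{Pe} G. Pearlstein, Variations of mixed Hodge structure, Higgs
fields, and quantum cohomology, Manuscripta Math. 102 (2000).

\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, Variation of mixed Hodge
structure I, Invent. Math. 80 (1985).

\bibitem[T]{T} N. Takao, Braid monodromies on proper curves and pro-$\ell$
Galois representations, J. Inst. Math. Jussieu 11 (2012).

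\bibitem[Z]{Z} S.-W. Zhang, Gross--Schoen cycles and dualising sheaves,
Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
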